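# Mutation preserves Heegaard Floer correction terms and the concordance invariants of the knot Floer complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that cutting a rational homology 3-sphere along a genus two surface and regluing by the hyperelliptic involution preserves its Heegaard Floer correction terms. It follows that knots related by Conway mutation, or more generally by genus two mutation, have the same knot Floer complex $CFK^\infty$ up to acyclic summands. In particular $\tau$, $\varepsilon$, $\Upsilon$, $\nu^+$ and the $V_k$ are mutation invariants. The statement about correction terms fails in genus three. The proof combines the Evens norm from $S^1$ to $\mathrm{Pin}(2)$ with the relative Bauer–Furuta invariant of a 4-manifold with $b^+=2$.

## 1. Introduction

Manifolds are smooth and oriented. Unless stated otherwise, Floer homology and equivariant cohomology have coefficients in $\mathbb F=\mathbb Z/2$. We write $K^r$ for the reverse of a knot $K$, and $-K$ for its reversed mirror image.

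A *hyperelliptic involution* $\iota$ of a closed connected surface $\Sigma$ of genus $g$ is an orientation-preserving involution whose quotient is a sphere. It has $2g+2$ fixed points and acts as $-1$ on $H_1(\Sigma)$. If $Y=M_1\cup_\Sigma M_2$, we call $Y'=M_1\cup_\iota M_2$ a *genus $g$ mutant* of $Y$. Two knots in $S^3$ are *genus two mutants* if they are related by this operation along a genus two surface disjoint from the knot.

*Conway mutation* instead cuts along a sphere meeting the knot in four points. It reglues by a half-turn that permutes these points freely. It is *positive* if the half-turn preserves the signs of the four intersection points. Up to the orientation of the knot, every Conway mutation is a composite of at most two genus two mutations [DGST].

### Previous results

Ozsváth and Szabó showed that Conway mutation can change bigraded knot Floer homology [OS3]. Zibrowius proved that it preserves the $\delta$-graded hat version [Zi], as conjectured by Baldwin and Levine [BL]. That theorem does not control the differentials or the Alexander grading, from which the concordance invariants are extracted. Genus two mutation can change even the $\delta$-graded groups [MS].

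Invariance of $\tau$ under Conway mutation was known for thin knots [BL, Zi] and for certain families of positive mutants [LC]. Baldwin and Sivek recorded the general case as open, for both Conway and genus two mutation. They showed that it would follow from their conjecture that genus two mutation preserves $\dim\widehat{HF}$ [BS].

In other theories, Kotelskiy, Watson and Zibrowius proved that Conway mutation preserves Rasmussen's invariant $s$ over every field [KWZ1]; see also [KWZ2]. Genus two mutation of homology spheres preserves the Casson invariant [Ki] and mod 2 instanton homology [Ru].

Mutation does not preserve concordance, and it can change the four-genus arbitrarily [KL]. The Conway knot is a positive mutant of a slice knot, but it is not slice [Pi] and has infinite concordance order [DKLT, GP].

### New results

Let $d(Y,\mathfrak t)$ be the correction term of [OS1].

**Theorem A.** *Let $Y=M_1\cup_\Sigma M_2$ be a rational homology sphere, where $\Sigma$ has genus at most two, and let $Y'$ be the mutant. There is a bijection $\mathfrak t\mapsto\mathfrak t'$ from $\mathrm{Spin}^c(Y)$ to $\mathrm{Spin}^c(Y')$ such that*
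$$d(Y,\mathfrak t)=d(Y',\mathfrak t').$$
*The structure $\mathfrak t'$ agrees with $\bar{\mathfrak t}$ on $M_1$ and with $\mathfrak t$ on $M_2$.*

**Theorem B.** *Let $K,K'\subset S^3$ be knots related by a sequence of Conway mutations and genus two mutations. Then there are acyclic complexes $A,A'$ and a graded, filtered chain homotopy equivalence*
$$CFK^\infty(K)\oplus A\simeq CFK^\infty(K')\oplus A'.$$

This relation is called *stable equivalence*. The stable equivalence class determines $\tau$, $\nu$, $\nu^+$, $\varepsilon$, $\Upsilon(t)$, the $V_k$, and the homomorphisms $\varphi_j$ [Ho, DHST]. So all of these are mutation invariants. In particular, Theorem B answers both questions about $\tau$ in [BS]. We do not settle the conjecture on $\dim\widehat{HF}$.

For $\tau$ and Conway mutation there is also an elementary proof, which works over every field.

**Theorem C.** *Let $K'$ be a Conway mutant of $K$, oriented to agree with $K$ outside the mutated ball, and put $Q=K\#-K'$. Then $g_4(Q\#Q)\le1$ if the mutation is positive, and $g_4(Q\#Q^r)\le 1$ otherwise.*

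*Consequently, every concordance homomorphism $\phi$ to $\mathbb Z$ with $|\phi|\le g_4$ is invariant under positive mutation. If $\phi$ is invariant under reversal, then it is invariant under all Conway mutations.*

Taking $\phi=s/2$ recovers the theorem of [KWZ1].

Theorems A and B rest on the following inequality.

**Theorem D.** *Let $W$ be a compact connected 4-manifold with $b_1(W)=0$ and $b^+(W)\le2$. Let $\sigma$ be an orientation-preserving involution of $W$ that has an isolated fixed point and acts trivially on $H^2(W;\mathbb R)$. Suppose that $\partial W=Z\sqcup\sigma Z$, where $Z=Z_1\sqcup\dots\sqcup Z_p$ is a union of rational homology spheres. If $\mathfrak s$ is a spin$^c$ structure with $\sigma^*\mathfrak s\cong\bar{\mathfrak s}$, then*
$$\sum_{i=1}^p d(Z_i,\mathfrak s|_{Z_i})\ \ge\ -\frac{\operatorname{sign}(W)}8 .$$

### Method

A genus $g$ mutation gives a 4-manifold $W$ with $b^+=b^-=g$, whose boundary is two copies of $Y\sqcup -Y'$ exchanged by an involution. Combining this involution with charge conjugation gives a $\mathrm{Pin}(2)$ symmetry of the Seiberg–Witten equations.

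The Floer homotopy type of $\partial W$ is then multiplicatively induced from $S^1$. The Evens norm [Ev] therefore turns the class defining $d$ into a $\mathrm{Pin}(2)$-equivariant class. The equivariant Euler class of $H^+(W)$ is nonzero exactly when $g\le2$, and this gives the inequality.

The role of $b^+\le2$ is the same as in Donaldson's Theorems B and C [Do] and their Floer-theoretic version by F. Lin [Li]. Floer homotopy types with symmetries coming from diffeomorphisms, including symmetries twisted by conjugation, are studied in [BH, KMT, Mo].

## 2. The 4-manifold of a mutation

Let $Y=M_1\cup_\Sigma M_2$ with $\Sigma$ connected. Let $\iota\neq\mathrm{id}$ be an orientation-preserving involution of $\Sigma$, and put $Y'=M_1\cup_\iota M_2$. Set $M_3=M_1$ and $M_4=M_2$.

In the boundary of the unit disc $\mathbb D\subset\mathbb C$, choose disjoint closed arcs $e_1,\dots,e_4$ in cyclic order, with $e_3=-e_1$ and $e_4=-e_2$. Define
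$$W=(\Sigma\times\mathbb D)\ \cup\ \bigcup_{i=1}^4 (M_i\times e_i).$$
Here $\partial M_i\times e_i$ is glued to $\Sigma\times e_i$ by the identity for $i=1,2$, and by $\iota\times\mathrm{id}$ for $i=3,4$. The formulas
$$\sigma(x,z)=(\iota x,-z)\ \text{ on }\Sigma\times\mathbb D,\qquad \sigma(m,z)=(m,-z)\ \text{ on }M_i\times e_i$$
are compatible with the gluing and define an orientation-preserving involution. We smooth corners equivariantly. The fixed set of $\sigma$ is the finite set $\operatorname{Fix}(\iota)\times\{0\}$.

There is one boundary component $Y_{i,i+1}$ between each pair of consecutive arcs. The two ends of $M_i\times e_i$ receive opposite orientations. So we can orient $W$ such that
$$Y_{12}\cong Y_{34}\cong Y,\qquad Y_{23}\cong Y_{41}\cong -Y'.$$
Thus $\partial W=Z\sqcup\sigma Z$ with $Z=Y_{12}\sqcup Y_{23}=Y\sqcup-Y'$.

For the rest of this section, $Y$ is a rational homology sphere and $\iota$ is hyperelliptic. By Mayer–Vietoris, $H_1(Y)$ and $H_1(Y')$ are quotients of $H_1(M_1)\oplus H_1(M_2)$. Since $\iota_*=-1$, the relations are $(x,-x)$ and $(x,x)$ respectively, for $x\in H_1(\Sigma)$. Hence
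$$H_1(Y)\to H_1(Y'),\qquad a_1+a_2\mapsto -a_1+a_2\qquad(a_i\in H_1(M_i))\tag{1}$$
is a well-defined isomorphism. In particular $Y'$ is a rational homology sphere.

**Lemma 2.1.** *We have $b_1(W)=0$ and $b^+(W)=b^-(W)=g$, and $\sigma$ acts trivially on $H_2(W;\mathbb Q)$.*

*Proof.* Use rational coefficients, and let $\lambda_i=\ker(H_1(\Sigma)\to H_1(M_i))$. Because $Y$ is a rational homology sphere, $H_2(M_i)=0$ and $H_1(\Sigma)=\lambda_1\oplus\lambda_2$, with each summand of dimension $g$. Since $\iota_*=-1$, we have $\lambda_3=\lambda_1$ and $\lambda_4=\lambda_2$.

By excision, $H_*(W,\Sigma\times\mathbb D)=\bigoplus_i H_*(M_i,\partial M_i)$. This vanishes in degree one. In degree two, the boundary map identifies the $i$th summand with $\lambda_i$. As $\Sigma$ is null-homologous in $W$, we get an exact sequence
$$0\to H_2(W)\to\lambda_1\oplus\lambda_2\oplus\lambda_1\oplus\lambda_2\xrightarrow{\ \text{sum}\ }H_1(\Sigma)\to H_1(W)\to0 .$$
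So $H_1(W)=0$, and $H_2(W)=\{(x,y,-x,-y)\}$ has dimension $2g$.

The involution exchanges opposite summands and acts as $-1$ on $H_1(\Sigma)$. It therefore sends $(x_1,x_2,x_3,x_4)$ to $(-x_3,-x_4,-x_1,-x_2)$. This is the identity on $H_2(W)$.

The intersection form is nondegenerate, since the boundary components are rational homology spheres. The classes $(x,0,-x,0)$ are carried by the closed two-sided hypersurface $M_1\cup(\Sigma\times\text{diameter})\cup M_3$. They therefore form an isotropic subspace of dimension $g$, and the signature is zero. ∎

**Lemma 2.2.** *There is a bijection $\mathfrak t\mapsto\mathfrak t'$, with the restrictions stated in Theorem A, such that $\mathfrak t\sqcup\mathfrak t'$ extends from $Z$ to a spin$^c$ structure $\mathfrak s$ on $W$ with $\sigma^*\mathfrak s\cong\bar{\mathfrak s}$.*

*Proof.* Fix a spin structure $\mathfrak u$ on $Y$. Spin structures on $\Sigma$ correspond naturally to quadratic refinements of the intersection form on $H_1(\Sigma;\mathbb F)$, so $\iota$ preserves all of them. The restrictions of $\mathfrak u$ to $\Sigma$, $M_1$ and $M_2$ therefore glue to a spin structure $\mathfrak u_W$ on $W$.

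Each piece $M_i\times e_i$ is attached along a connected set. So a spin structure on $W$ is determined by its restrictions to the five pieces, and $\sigma^*\mathfrak u_W\cong\mathfrak u_W$. Let $\mathfrak u'$ be the restriction of $\mathfrak u_W$ to $Y_{23}$.

Write $\mathfrak t=\mathfrak u+PD(a_1+a_2)$, where $a_i$ is a 1-cycle in the interior of $M_i$. Put $\mathfrak t'=\mathfrak u'+PD_{Y'}(-a_1+a_2)$. By (1), this defines a bijection, and it has the stated restrictions.

Let $c=a_1\times e_1+a_2\times e_2$, with the two terms oriented so that the boundary of $c$ in $Y_{12}$ is $a_1+a_2$. The relative cycle $c-\sigma c$ has boundary $a_1+a_2$ in $Y_{12}$ and $a_1-a_2$ in $Y_{23}=-Y'$. Hence $\mathfrak s=\mathfrak u_W+PD[c-\sigma c]$ restricts to $\mathfrak t$ and $\mathfrak t'$. Since $\sigma$ negates $[c-\sigma c]$, we have $\sigma^*\mathfrak s\cong\bar{\mathfrak s}$. ∎

## 3. The norm from $S^1$ to $\mathrm{Pin}(2)$

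Write $G=\mathrm{Pin}(2)=S^1\cup JS^1$, where $J^2=-1$ and $Jz=\bar zJ$. Let $\tilde{\mathbb R}$ be the sign representation of $G/S^1$, and let $\mathbb H$ be the standard representation. Then
$$H^*(BS^1)=\mathbb F[U],\qquad H^*(BG)=\mathbb F[q,v]/(q^3),$$
where $U$, $q$ and $v$ are the mod 2 Euler classes of $\mathbb C$, $\tilde{\mathbb R}$ and $\mathbb H$; see [Ma2, §2].

For a representation $P$, the reduced Borel cohomology of the one-point compactification $S^P$ is free of rank one on the Thom class $\theta_P$. An equivariant linear injection $P\to P'$ pulls $\theta_{P'}$ back to $e(P'/P)\,\theta_P$. We write $\theta$ for the Thom class when $P$ is clear.

For a pointed $S^1$-space $X$, let $\mathcal NX=X\wedge X$ with the $G$-action
$$z(x,y)=(zx,\bar zy),\qquad J(x,y)=((-1)\cdot y,\ x),$$
where $-1$ acts as an element of $S^1$. The functor $\mathcal N$ preserves equivariant homotopy equivalences. It satisfies
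$$(\mathcal NX)^{S^1}=\mathcal N(X^{S^1}),\qquad \mathcal N S^{\mathbb R^s\oplus\mathbb C^k}=S^{\mathbb R^s\oplus\tilde{\mathbb R}^s\oplus\mathbb H^k}.$$

**Lemma 3.1.** *Let $X$ have the pointed homotopy type of a finite $S^1$-CW complex, with $X^{S^1}\simeq S^s$. If $U^k\theta\in\tilde H^*_{S^1}(X^{S^1})$ extends over $X$, then $v^k\theta\in\tilde H^*_G((\mathcal NX)^{S^1})$ extends over $\mathcal NX$.*

*Proof.* We first construct the Evens norm in this setting. Put $B=(EG_+\wedge X)/S^1$, and consider
$$(EG_+\wedge\mathcal NX)/S^1\to B\wedge B,\qquad [e,x,y]\mapsto([e,x],[J^{-1}e,y]).$$
This is well defined, because $J^{-1}z=\bar zJ^{-1}$. It intertwines the action of $G/S^1=\mathbb Z/2$ with the exchange of factors, because $[Je,(-1)\cdot y]=[J^{-1}e,y]$. The $\mathbb Z/2$-Borel cohomology of its source is $\tilde H_G^*(\mathcal NX)$.

A class $\xi\in\tilde H^n_{S^1}(X)=\tilde H^n(B)$ has a Steenrod external square in $\tilde H^{2n}_{\mathbb Z/2}(B\wedge B)$. This square is natural, and its underlying nonequivariant class is $\xi\times\xi$ [SE, Ch. VII]. Let $\mathcal N\xi\in\tilde H^{2n}_G(\mathcal NX)$ be its pullback.

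The operation $\xi\mapsto\mathcal N\xi$ is natural in $X$, and nonequivariantly it is the external square. So it takes the Thom class of a representation sphere to a Thom class. Naturality for the inclusion $S^{\mathbb R^s}\subset S^{\mathbb R^s\oplus\mathbb C^k}$ gives
$$\mathcal N(U^k\theta)=v^k\theta.$$
Thus if $\xi$ extends $U^k\theta$, then $\mathcal N\xi$ extends $v^k\theta$. ∎

## 4. Proof of Theorem D

### 4.1. Results quoted from Seiberg–Witten theory

We use the standard $S^1$-equivariant theory. Nothing in this subsection involves $\sigma$. The subscripts $\mathbb R$ and $\mathbb C$ denote the form part and the spinor part of a space of configurations.

**Three-manifolds** [Ma1; Ma2, §§2–3]. Let $Y$ be a rational homology sphere with a metric, a spin$^c$ structure $\mathfrak t$, and a base connection with flat determinant. The Coulomb slice
$$\mathcal V(Y)=i\ker d^*\oplus\Gamma(S)$$
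carries the self-adjoint operator $(*d,D)$. For large $\mu$, let $V(Y)$ and $V^-(Y)$ be the sums of its eigenspaces with eigenvalues in $[-\mu,\mu]$ and $[-\mu,0]$ respectively.

The projected Seiberg–Witten vector field defines an $S^1$-equivariant flow on $V(Y)$. It is cut off far outside the bounded region we use. On $V_{\mathbb R}(Y)$ it is the linear flow $e^{-t*d}$.

A large ball isolates a compact invariant set $\mathcal S(Y)$. Its Conley index $I(Y)$ has the homotopy type of a finite $S^1$-CW complex, with $I(Y)^{S^1}\simeq S^{V^-_{\mathbb R}(Y)}$. Let $k(Y)$ be the least $k$ for which $U^k\theta$ extends from the fixed set to $I(Y)$. The Frøyshov invariant is
$$\delta(Y,\mathfrak t)=k(Y)-\dim_{\mathbb C}V^-_{\mathbb C}(Y)-n(Y).\tag{2}$$
Here $n(Y)\in\mathbb Q$ is Manolescu's correction term, which is determined by the spectra of the Dirac and odd signature operators. We use the known identity
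$$d(Y,\mathfrak t)=2\delta(Y,\mathfrak t).\tag{3}$$
It follows from [LM] and the graded equivalence of monopole and Heegaard Floer homology [KLT, CGH, Ta, CG, Ra].

**Four-manifolds** [Ma1, §9; Kh, §§2–4; see also KLS]. Let $W$ be compact and connected, with $b_1(W)=0$ and with boundary a union of rational homology spheres. Fix a spin$^c$ structure with torsion first Chern class. Choose a metric and a base connection with flat determinant, both of product form near the boundary.

Let $\mathcal V$, $V$ and $V^-$ be the direct sums of the spaces above over the boundary components, and let $\varphi$ be the product flow on $V$. Let $\Pi$ and $\Pi^-$ be the spectral projections of $\mathcal V$ to $(-\infty,\mu]$ and $(-\infty,0]$.

Let $\Omega^1_{CC}$ be the space of coclosed 1-forms $a$ on $W$ such that $a|_{\partial W}$ is coclosed and $*a$ has integral zero over each boundary component. Then $\Omega^1=\Omega^1_{CC}\oplus d\Omega^0$ [Kh, Prop. 1]. With the usual Sobolev completions, put
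$$\mathcal E=i\Omega^1_{CC}\oplus\Gamma(S^+),\qquad\mathcal E'=i\Omega^+\oplus\Gamma(S^-).$$
We have the Seiberg–Witten map $SW:\mathcal E\to\mathcal E'$, which satisfies $SW(a,0)=(d^+a,0)$, and the restriction map $r:\mathcal E\to\mathcal V$. The operator
$$\Lambda=(d^+,D^+)\oplus\Pi^-r:\ \mathcal E\to\mathcal E'\oplus\Pi^-\mathcal V$$
is Fredholm [Kh, Prop. 2]. Its two parts have indices
$$\operatorname{ind}\Lambda_{\mathbb R}=-b^+(W),\qquad \operatorname{ind}_{\mathbb C}\Lambda_{\mathbb C}=\sum_{Y\subset\partial W}n(Y)-\frac{\operatorname{sign}(W)}8.\tag{4}$$

Take an increasing sequence of finite-dimensional $S^1$-invariant subspaces $E'\subset\mathcal E'$ with dense union, together with sequences $\mu\to\infty$ and $\epsilon\to0$. Put
$$E=\Lambda^{-1}(E'\oplus V^-),\qquad f=\mathrm{pr}_{E'}\circ SW|_E.$$
The compactness results of finite-dimensional approximation give a radius $R$ and a large closed ball $\mathcal A\subset V$ about the origin. Sufficiently far along the sequences, these have the following properties.

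* **(a)** $E'\oplus V^-$ is transverse to the image of $\Lambda$.
* **(b)** $\mathcal A$ is an isolating neighbourhood of $\mathcal S=\prod_{Y\subset\partial W}\mathcal S(Y)$.
* **(c)** The compact sets
$$C_1=\Pi r\{x\in E:\|x\|\le R,\ \|f(x)\|\le\epsilon\},$$
$$C_2=\Pi r\{x\in E:\|x\|=R,\ \|f(x)\|\le\epsilon\}$$
lie in $\mathcal A$. A forward orbit that starts in $C_1$ and stays in $\mathcal A$ never meets $\partial\mathcal A$. No forward orbit that starts in $C_2$ stays in $\mathcal A$.

**Conley theory** [Sa, §4]. For an index pair $(N,L)$, the flow induces a continuous semiflow on $N/L$. Two index pairs for the same isolated invariant set are related by canonical homotopy equivalences. Such an equivalence sends $y$ either to the base point or to $\varphi_T(y)$, for a fixed large $T$. The second alternative holds near the invariant set. These maps and their homotopies are defined by the flow, so they respect any symmetry of the flow and the pairs.

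### 4.2. The symmetry

Now assume the hypotheses of Theorem D. The class $c_1(\mathfrak s)$ is negated by $\sigma$, and its real image is fixed by $\sigma$. So it is torsion. Choose a $\sigma$-invariant metric that is a product near the boundary.

**Lemma 4.2.** *There is an antilinear isometry $J$ of $S^+\oplus S^-$ that covers $\sigma$, is compatible with Clifford multiplication by real vectors, and satisfies $J^2=-1$.*

*Proof.* An isomorphism $\sigma^*\mathfrak s\cong\bar{\mathfrak s}$ gives a map $J$ with all these properties except possibly the last. Its square is a gauge transformation $u$. Since $u$ commutes with $J$, we have $u\circ\sigma=\bar u$.

As $b_1(W)=0$, we can write $u=e^{ih}$ for a real function $h$. Then $h+h\circ\sigma$ is a constant in $2\pi\mathbb Z$. Replacing $J$ by $e^{-ih/2}J$ changes its square to $e^{i(h+h\circ\sigma)/2}$, which is the constant $+1$ or the constant $-1$.

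At an isolated fixed point $x$ we have $d\sigma=-1$. So $J_x$ commutes with Clifford multiplication by real 2-forms, which act on $S^+_x\cong\mathbb C^2$ as $\mathfrak{su}(2)$. By Schur's lemma, $J_x$ acts on $S_x^+$ as a unit complex multiple of the standard quaternionic structure. Its square is therefore $-1$. ∎

The map $J$ acts as an affine involution on the affine space of connections that have flat determinant and product form on the collar. Take a fixed point as the base connection.

Let $J$ act on imaginary forms by $a\mapsto-\sigma^*a$. Together with the constant gauge transformations, this gives isometric actions of $G$ on $\mathcal E$, $\mathcal E'$ and $\mathcal V$. The action of $J$ is pullback by an orientation-preserving isometry, followed by charge conjugation. Both operations preserve the Seiberg–Witten equations and the gauge conditions above. Hence $SW$, $r$, $\Pi$, $\Pi^-$ and $\varphi$ are $G$-equivariant.

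Choose the spaces $E'$ to be $G$-invariant, replacing $E'$ by $E'+JE'$ if necessary. Then $E$, $\mathcal A$, $C_1$ and $C_2$ are $G$-invariant, and $f$ is equivariant. Fix a stage at which (a)–(c) hold. Since $J$ is antilinear on spinors and $J^2=-1$, we have
$$E_{\mathbb C}\cong\mathbb H^{b},\qquad E'_{\mathbb C}\cong\mathbb H^{b'}$$
for some $b$ and $b'$.

Let $k$, $m$ and $n$ be the sums of $k(Z_i)$, $\dim_{\mathbb C}V^-_{\mathbb C}(Z_i)$ and $n(Z_i)$ over the components of $Z$. By (2) and (3),
$$\sum_i d(Z_i,\mathfrak s|_{Z_i})=2(k-m-n).\tag{5}$$
The map $J$ identifies the spectra of the operators on $Z_i$ and on $\sigma Z_i$. So (4) and (a) give
$$2b-2b'=2m+2n-\frac{\operatorname{sign}(W)}8.\tag{6}$$

### 4.3. The equivariant Bauer–Furuta map

Choose an $S^1$-invariant index pair in a small neighbourhood of each $\mathcal S(Z_i)$. Let $(N_Z,L_Z)$ be their product, and put $I=N_Z/L_Z=\bigwedge_iI(Z_i)$. In $V=V(Z)\oplus JV(Z)$, the pair
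$$(N,L)=(N_Z,L_Z)\times(JN_Z,JL_Z)$$
is a $G$-invariant index pair for $\mathcal S$, contained in $\mathcal A$. The map $(x,y)\mapsto x+Jy$ gives a $G$-homeomorphism
$$\mathcal NI\cong N/L.$$

For $T>0$, define a $G$-equivariant function $\psi:C_1\to N/L$ by
$$\psi(y)=\begin{cases}\varphi_{2T}(y)&\text{if }\varphi_{[0,T]}(y)\subset\mathcal A\text{ and }\varphi_{[T,2T]}(y)\subset N\setminus L,\\ \ast&\text{otherwise.}\end{cases}$$

**Lemma 4.3.** *For large $T$, the function $\psi$ is continuous and sends $C_2$ to the base point.*

*Proof.* By (b) and compactness, there is a $T_0$ such that $\varphi_{[-T_0,T_0]}(y)\subset\mathcal A$ implies $y\in\operatorname{int}(N\setminus L)$. Consider the closed set
$$C=\{y\in C_1:\varphi_{[0,2T]}(y)\subset\mathcal A\}.$$
By (c) and compactness, for large $T\ge T_0$ it is disjoint from $C_2$ and satisfies $\varphi_{[0,T_0]}(C)\subset\operatorname{int}\mathcal A$. By the choice of $T_0$, we also have $\varphi_{[T_0,T]}(C)\subset\operatorname{int}(N\setminus L)$. So $C$ lies in the relatively open set
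$$O=\{y\in C_1:\varphi_{[0,T]}(y)\subset\operatorname{int}\mathcal A,\ \ \varphi_T(y)\in\operatorname{int}(N\setminus L)\}.$$
On $O$, the function $\psi$ is $\varphi_T$ followed by the time-$T$ map of the semiflow on $N/L$, so it is continuous there. On the open set $C_1\setminus C$, which contains $C_2$, it is constantly the base point. ∎

Model $S^E$ as the ball of radius $R$ modulo its boundary, and $S^{E'}$ as the ball of radius $\epsilon$ modulo its boundary. By Lemma 4.3 there is a pointed $G$-map
$$F:S^E\to S^{E'}\wedge\mathcal NI,\qquad F(x)=\begin{cases}f(x)\wedge\psi(\Pi rx)&\text{if }\|f(x)\|\le\epsilon,\\ \ast&\text{otherwise.}\end{cases}$$
Let $F_0:S^{E_{\mathbb R}}\to S^{E'_{\mathbb R}}\wedge(\mathcal NI)^{S^1}$ be its restriction to the $S^1$-fixed sets.

### 4.4. The map on fixed sets

**Lemma 4.4.** *In $G$-equivariant cohomology, $F_0^*(\theta_{E'_{\mathbb R}}\times\theta)=q^{b^+(W)}\theta_{E_{\mathbb R}}$.*

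*Proof.* We first show that $\Lambda_{\mathbb R}$ is injective with cokernel $\tilde{\mathbb R}^{b^+}$.

Represent a maximal positive definite subspace of $H^2(W,\partial W;\mathbb R)\cong H^2(W;\mathbb R)$ by a $b^+$-dimensional space $P$ of closed 2-forms supported in the interior. Since $\sigma$ acts trivially on this cohomology group, we may average and assume that these forms are $\sigma$-invariant.

Suppose that $\Lambda_{\mathbb R}(ia)=(i\omega^+,0)$ with $\omega\in P$. Then $\eta=\omega-da$ is anti-self-dual, and Stokes' theorem gives
$$-\|\eta\|_{L^2}^2=\int_W\eta\wedge\eta=[\omega]^2+\int_{\partial W}a\wedge da .$$
The boundary term is nonnegative, because $\Pi^-r(ia)=0$ places $a|_{\partial W}$ in the positive spectral subspace of $*d$. Hence $\omega=0$ and $da=0$. As $b_1(W)=0$, the form $a$ is exact. Since it lies in $\Omega^1_{CC}$, it is zero.

Thus $\Lambda_{\mathbb R}$ is injective, and $iP$ injects into its cokernel. By (4), $iP$ is the whole cokernel. The element $J$ acts on it by $-\sigma^*=-1$, as claimed. By (a), the restriction $\Lambda_{\mathbb R}:E_{\mathbb R}\to E'_{\mathbb R}\oplus V^-_{\mathbb R}$ has the same cokernel.

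The $S^1$-fixed part of $(N,L)$ is an index pair for the origin under the hyperbolic linear flow on $V_{\mathbb R}$. Apply the canonical equivalence to the standard index pair given by a product of small stable and unstable discs, and then project to the unstable disc. This gives a $G$-homotopy equivalence $(\mathcal NI)^{S^1}\to S^{V^-_{\mathbb R}}$.

Let $F_1$ be the composite of $F_0$ with this equivalence. For a fixed $T'$, it sends each $a\in E_{\mathbb R}$ either to the base point or to
$$\Lambda'(a)=(d^+a,\ e^{-T'*d}\,\Pi^-ra).$$
The second alternative holds near $a=0$. The map $\Lambda'$ is an equivariant linear injection with cokernel $\tilde{\mathbb R}^{b^+}$. So $F_1^{-1}(0)=\{0\}$, and $F_1=\Lambda'$ near $0$. By excision, $F_1$ and $\Lambda'$ pull the Thom class back to the same class, which is $q^{b^+}\theta_{E_{\mathbb R}}$. ∎

### 4.5. Conclusion

The product of the classes defining the $k(Z_i)$ extends $U^k\theta$ over $I$. By Lemma 3.1, there is a class $\zeta\in\tilde H^*_G(\mathcal NI)$ that restricts to $v^k\theta$ on the $S^1$-fixed set. By the Thom isomorphism,
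$$F^*(\theta_{E'}\times\zeta)=c\,\theta_E\qquad\text{for some }c\in H^*(BG).$$
Restrict this equation to the $S^1$-fixed sets. The classes $\theta_E$ and $\theta_{E'}$ restrict to $v^b\theta_{E_{\mathbb R}}$ and $v^{b'}\theta_{E'_{\mathbb R}}$. Lemma 4.4 then gives
$$q^{b^+}v^{\,b'+k}=c\,v^{\,b}\qquad\text{in }\mathbb F[q,v]/(q^3).$$
Since $b^+\le2$, the left side is a nonzero monomial. It is divisible by $v^b$ only if $k\ge b-b'$. By (5) and (6),
$$\sum_i d(Z_i,\mathfrak s|_{Z_i})=2(k-m-n)\ \ge\ 2(b-b'-m-n)=-\frac{\operatorname{sign}(W)}8 .$$
This proves Theorem D. ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A.** By Lemmas 2.1 and 2.2, the triple $(W,\sigma,\mathfrak s)$ of Section 2 satisfies the hypotheses of Theorem D, with signature zero and $Z=Y\sqcup-Y'$. Since $d$ changes sign under orientation reversal, we get
$$d(Y,\mathfrak t)-d(Y',\mathfrak t')\ge0.$$
As $b^-(W)=g\le2$, Theorem D also applies to $-W$. This gives the opposite inequality. ∎

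**Proof of Theorem B.** We use three known facts.

1. $CFK^\infty$ takes connected sums to tensor products, and its homotopy type is unchanged by reversing the knot [OS2].
2. $d(S^3_1(K))=-2V_0(K)$ [NW, Prop. 1.6]. This vanishes if $K$ is slice.
3. If $V_0(K)=V_0(-K)=0$, then $CFK^\infty(K)$ is homotopy equivalent to the direct sum of the complex of the unknot and an acyclic complex [Ho, Prop. 3.11].

Stable equivalence is transitive. By fact 1 and [DGST], it suffices to treat a single genus two mutation along a surface $\Sigma$. Label the sides so that $K\subset M_2$.

Let $K_0$ be any knot. Forming the connected sum in a small ball disjoint from $\Sigma$ shows that $K\#K_0$ and $K'\#K_0$ are genus two mutants. Formula (1) also defines an isomorphism between the first homology groups of their exteriors, and it is the identity on classes from the boundary torus. So the Seifert longitudes correspond.

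Hence $S^3_1(K\#K_0)$ and $S^3_1(K'\#K_0)$ are genus two mutant integer homology spheres. Theorem A and fact 2 give
$$V_0(K\#K_0)=V_0(K'\#K_0)\qquad\text{for every knot }K_0.$$
Taking $K_0=-K$ and $K_0=-K'$ yields
$$V_0(K'\#-K)=0=V_0(K\#-K').$$
So fact 3 applies to $K'\#-K$. It also applies to the slice knot $K\#-K$. Bracketing the triple connected sum in two ways, we obtain
$$CFK^\infty(K)\oplus A\ \simeq\ CFK^\infty(K\#-K\#K')\ \simeq\ CFK^\infty(K')\oplus A'$$
with $A$ and $A'$ acyclic. ∎

## 6. Proof of Theorem C

Apply the construction of Section 2 with $\Sigma$ the Conway sphere, $\iota$ the half-turn, and $M_1$ the mutated ball. The gluing maps extend over the balls. So $W$ is the complement of four open balls in
$$S^4=(S^2\times\mathbb D)\cup(B^3\times\partial\mathbb D).$$

Put $P=K\cap\Sigma$ and $T_i=K\cap M_i$. Consider the properly embedded $\sigma$-invariant surface
$$\Gamma=(P\times\mathbb D)\cup\bigcup_{i=1}^4(T_i\times e_i).$$
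It consists of four discs and eight bands, so $\chi(\Gamma)=-4$. It is connected because $K$ is connected. It meets each of the four boundary spheres in a knot.

Give the points of $P$ their intersection signs. A double transposition preserves every partition of four points into two pairs, so $\iota$ either preserves all signs or reverses all signs. Every band therefore joins two discs of opposite sign. If we orient each disc according to its sign, the orientations extend over the bands. Thus $\Gamma$ is orientable, and it has genus one.

Orient $\Gamma$ so that its boundary in $Y_{12}$ is $K$. The two ends of $(M_2,T_2)\times e_2$ are oppositely oriented, so its boundary in $Y_{23}$ is $-K'$. The involution $\sigma$ preserves the orientation of $\Gamma$ exactly when the mutation is positive. The other two boundary knots are therefore $K$ and $-K'$ in the positive case, and their reverses otherwise.

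Remove from $W$ neighbourhoods of three disjoint arcs in $\Gamma$ that join up the four boundary components. What remains is a genus one surface in $B^4$. It is bounded by $Q\#Q$ in the positive case and by $Q\#Q^r$ otherwise.

Under the hypotheses on $\phi$, it follows that $|2\phi(K)-2\phi(K')|\le1$. Since $\phi$ takes integer values, $\phi(K)=\phi(K')$. ∎

## 7. Further consequences and sharpness

Let $B_n(K)$ denote the $n$-fold cyclic branched cover of $K$.

**Corollary 7.1.** *If $K'$ is a positive Conway mutant of $K$, then $B_3(K)$ and $B_3(K')$ have the same multiset of correction terms.*

*Proof.* Identify the Conway sphere with $\mathbb{CP}^1$ so that the half-turn is $x\mapsto-x$, the positive points are $\pm1$, and the negative points are $\pm2$. Its preimage in $B_n(K)$ is the genus $n-1$ curve
$$y^n=\frac{x^2-1}{x^2-4}.$$
The lift $(x,y)\mapsto(-x,y)$ commutes with the deck group, so regluing by it gives $B_n(K')$. Its quotient is the $y$-sphere, so it is hyperelliptic. Thus $B_n(K')$ is a genus $n-1$ mutant of $B_n(K)$. For $n=3$ these manifolds are rational homology spheres, and Theorem A applies. ∎

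**Theorem A fails in genus three.** The Conway knot $C$ is a positive mutant of the slice Kinoshita–Terasaka knot $KT$ [Pi]. By the proof above, the integer homology spheres $B_4(C)$ and $B_4(KT)$ are genus three mutants. Golla and Pinzón-Caicedo show that $d(B_4(C))\neq0$ [GP], whereas $d(B_4(KT))=0$. Theorem A shows that correction terms of cyclic branched covers of smaller degree cannot distinguish any pair of positive mutants.

**Theorem B has no analogue for $s$.** By [DKLT], there is a pattern $P$ with $s(P(-C))=0$ and $s(P(\text{unknot}))=2$. A genus two mutation of a companion induces one of its satellites. So $P(-C)$ is related by genus two mutations to the $P$-satellite of a slice knot, which has $s=2$. Thus genus two mutation can change $s$, although it preserves $\tau$.

Theorem D also applies to symmetric knots. A knot is *strongly positive amphichiral* if it is preserved, with its orientation, by the involution $\rho(x)=-x$ of $\mathbb R^3\cup\{\infty\}$.

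**Corollary 7.2.** *If $K$ is strongly positive amphichiral, then $CFK^\infty(K)$ is stably equivalent to the complex of the unknot.*

*Proof.* The involution acts freely on $K$. On an invariant tubular neighbourhood $S^1\times D^2$ it has the form $(w,z)\mapsto(-w,\bar z)$. It negates the meridian and fixes the class of the Seifert longitude, so that longitude is $S^1\times\{1\}$. The same formula therefore extends $\rho$ over the zero-surgery $Y_0$.

The involution $\rho$ preserves both spin structures of $Y_0$, because exactly one of their restrictions to the knot exterior extends over $S^3$. It fixes $H_2(Y_0)$, because it reverses both the orientation and $H_1(Y_0)$.

Let $\sigma(y,t)=(\rho y,-t)$ on $Y_0\times[-1,1]$. This preserves orientation and has isolated fixed points. Attach a 2-handle along a meridian in $Y_0\times\{1\}$ so as to produce $S^3_1(K)$, and attach its $\sigma$-image at the other end.

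The result $W$ has $H_1(W)=0$, $b_2(W)=2$, and boundary two copies of $S^3_1(K)$. The spin structure that extends over the first handle also extends over the second. So $W$ has a unique spin structure, which is $\sigma$-invariant.

The generator of $H_2(Y_0)$ is a nonzero isotropic vector in $H_2(W;\mathbb R)$, so the intersection form is hyperbolic. An isometry of a hyperbolic plane that fixes a nonzero isotropic vector is the identity. Hence $\sigma$ acts trivially on $H_2(W;\mathbb R)$.

Theorem D gives $-2V_0(K)=d(S^3_1(K))\ge0$. Since $V_0\ge0$, we get $V_0(K)=0$. The same argument applies to $-K$, and fact 3 of Section 5 finishes the proof. ∎
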